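\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MAS}{\textsf{MAS}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\adv}{\mathsf{adv}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\Over}{\mathsf{Over}}
\newcommand{\Draw}{\mathsf{Draw}}
\newcommand{\Est}{\mathsf{Est}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}

\title{Beating the random ordering in near-$\sqrt n$ space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximum acyclic subgraph (\MAS) is the constraint satisfaction problem of ordering the $n$ vertices of a directed graph so that as many edges as possible point forward. A random ordering gives a $\frac12$-approximation. Any better constant ratio is Unique-Games-hard, and needs $\Omega(n)$ space in a single streaming pass.

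We show that for every $\delta>0$ there is an $\epsilon>0$ such that the value of \MAS{} can be $(\frac12+\epsilon)$-approximated with $O(n^\delta)$ passes and $O(n^{1/2+\delta})$ space. This holds for all graphs and all stream orders, and the exponent $\frac12$ is optimal. So for this problem, sublinear space gives a better ratio than polynomial time can, under standard assumptions. The same ratio is achievable with $O(n^{1/2+\delta})$ queries to the graph.

The algorithm samples pieces of the graph on which the random walk is close to having low rank. In each piece, it guesses the values of certain functions of an optimal ordering on $n^{O(\delta)}$ vertices. A short boosting process, which can be evaluated locally, turns the right guess into an ordering that beats the random one.
\end{abstract}

\section{Introduction}

This paper compares sublinear-space streaming algorithms for constraint satisfaction problems (CSPs) with polynomial-time algorithms. We first fix the problem and the models.

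\subsection{Setup: The streaming approximability of \MAS}

An instance $\Psi$ of \MAS{} is a loopless directed multigraph with $n$ vertices and $1\le m\le\mathrm{poly}(n)$ edges. An edge $u\to v$ is the constraint that $u$ comes before $v$. Given an ordering of the vertices, satisfied edges are called \emph{forward} and the rest \emph{backward}. The \emph{value} $\val_\Psi\in[\frac12,1]$ is the largest possible fraction of forward edges. An \emph{$\alpha$-approximation} outputs a number in $[\alpha\val_\Psi,\val_\Psi]$ with probability at least $\frac23$.

A \emph{$p$-pass streaming algorithm} reads the edges $p$ times, in an adversarial order. As is standard, it is charged for the memory it keeps between edges, and its running time is unrestricted. A \emph{query algorithm} knows $n$ and $m$. It may ask for the total degree of a vertex, for a uniformly random edge at a vertex (incoming or outgoing), or for a uniformly random edge of $\Psi$.

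\subsection{Prior work and motivations}

\subsubsection{Prior results on streaming CSPs}

The optimal $O(\log n)$-space sketches for finite CSPs measure the \emph{biases} of variables \cite{CGSV24}. Boyland, Hwang, Prasad, Singer, and Velusamy \cite{BHP+22} computed the resulting ratios for several families of symmetric predicates. For \textsf{Max-$k$AND} the ratio is $(2-o(1))2^{-k}$. They observed that this matches an early LP-based algorithm, while semidefinite programming achieves $\Omega(k2^{-k})$.

Later work explained the role of the LP. The integrality ratio of the basic LP is attainable in one pass and sublinear space \cite{ABF26}, or in $O(1)$ passes and $O(\log n)$ space \cite{FMW25}. Exceeding it takes $\Omega(n)$ space in one pass and $\Omega(\sqrt n/p)$ space in $p$ passes \cite{FMW26}. In these regimes, streaming therefore never gives a better ratio than polynomial time. Much less is known about multiple passes with space between $\sqrt n$ and $n$; see \cite{Sin25}.

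For \MAS{}, sorting vertices by the sign of their bias gives value at least $\frac12+\frac1{4m}\sum_v|\deg^+(v)-\deg^-(v)|$, but a nearly acyclic graph can have no bias at all. Singer, Sudan, and Velusamy \cite{SSV21} proved that any constant ratio above $\frac12$ needs $\Omega(n)$ space in one pass. Guruswami, H\aa stad, Manokaran, Raghavendra, and Charikar \cite{GHM+11} proved that any such ratio is $\mathbf{NP}$-hard under the Unique Games Conjecture, a proof of which was recently announced \cite{Ope26}.

\subsubsection{Questions from previous work}

We address two questions left by this line of work.
\begin{enumerate}
\item Can any sublinear-space algorithm beat the random ordering for \MAS?
\item In the remaining multi-pass regime, are streaming algorithms still limited to the ratios achievable in polynomial time?
\end{enumerate}

\subsection{Our results}

Our main theorem answers the first question positively. Given the hardness of \MAS{}, it answers the second negatively unless $\mathbf{NP}\subseteq\mathbf{BPP}$.

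\begin{theorem}\label{thm:main}
For every $\delta>0$ there are an $\epsilon>0$ and a streaming $(\frac12+\epsilon)$-approximation for \MAS{} that uses $O(n^{\delta})$ passes and $O(n^{1/2+\delta})$ space.
\end{theorem}

The algorithm examines very little of the graph.

\begin{theorem}\label{thm:query}
For every $\delta>0$ there are an $\epsilon>0$ and a $(\frac12+\epsilon)$-approximation for \MAS{} that makes $O(n^{1/2+\delta})$ queries in $O(n^\delta)$ adaptive rounds.
\end{theorem}

The exponent $\frac12$ cannot be lowered. This follows by a short reduction from the communication lower bound of Fei, Minzer, and Wang \cite{FMW26}, given in Appendix~\ref{sec:misc}.

\begin{proposition}\label{prop:lb}
For every $\epsilon>0$, a $p$-pass $(\frac12+\epsilon)$-approximation for \MAS{} needs $\Omega(\sqrt n/p)$ space.
\end{proposition}

\subsection{Related work}

Collisions of random walks were used to test bipartiteness by Goldreich and Ron \cite{GR99}. See \cite{PY23,FR26,Yos26} for recent work on \textsf{Max-Cut} and unique games. In polynomial time, an \MAS{} instance of value $\frac12+\gamma$ can be given an ordering of value $\frac12+\Omega(\gamma/\log n)$ \cite{CMM07}.

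Splitting a graph into pieces with few large eigenvalues, and then searching the top eigenspace of each, is the strategy of Arora, Barak, and Steurer \cite{ABS15} and Kolla \cite{Kol11} for unique games. We also borrow several tools:
\begin{itemize}[nosep]
\item bidirectional estimation of walk probabilities \cite{BL15};
\item recursive level tests that stop early \cite{KMNT20};
\item entropy increments along a walk \cite{BDKY15};
\item column sampling \cite{DKM06};
\item boosting against a family of tests \cite{TTV09};
\item degree reduction by copying variables, as in \cite{FMW25}.
\end{itemize}
We prove each of these in the form we need.

\section{Our techniques}

\subsection{Reduction to nearly regular graphs}

Call a loopless directed multigraph $H=(V,E)$ on $N$ vertices \emph{nearly regular} if, for a known $d\le2\ln^2N$, all total degrees are at most $d$ and $|E|\ge(1-o(1))dN/2$. A \emph{query to $H$} returns either a uniformly random vertex or all the edges at a given vertex. The following lemma is proved in Appendix~\ref{sec:misc}.

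\begin{lemma}\label{lem:regular}
For every $\Psi$ there is a random graph $H$ on $N=\Theta(n\log n)$ vertices which, with probability $1-o(1)$, is nearly regular and has $\val_H=\val_\Psi\pm o(1)$. A batch of $b$ queries to $H$ can be answered with $b\cdot\mathrm{polylog}(n)$ queries to $\Psi$ in $O(1)$ rounds.
\end{lemma}

From now on $H$ is nearly regular, $N\to\infty$, and $\beta\le\frac1{40}$ is a constant with $1/\beta$ an integer. A procedure is \emph{cheap} if in expectation it makes $N^{1/2+O(\beta)}$ queries to $H$ in $N^{O(\beta)}$ rounds. The constants in these exponents are absolute. A procedure that makes $N^{O(\beta)}$ calls to cheap procedures is cheap, and we apply this rule only an absolute number of times. Our goal is the following.

\begin{theorem}\label{thm:tester}
There are an $\epsilon=\epsilon(\beta)>0$ and a cheap procedure which, with probability $1-o(1)$, accepts if $\val_H\ge1-\epsilon$ and rejects if $\val_H\le\frac12+\epsilon$.
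\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:query}]
Take $\beta$ to be a small multiple of $\delta$. Run the procedure on $H$, aborting if it exceeds $100$ times the bound on its expected cost. Output $\frac12+\frac\epsilon2$ if it accepts and $\frac12$ otherwise. Barring an error, $\val_\Psi\ge\frac12+\frac\epsilon2$ in the first case and $\val_\Psi\le1-\frac\epsilon2$ in the second. So the ratio is at least $\frac12+\frac\epsilon4$.

A streaming algorithm answers a round of queries to $\Psi$ in two passes. The first counts the relevant edges, and the second picks out edges with randomly chosen indices. It stores all the answers.
\end{proof}

\subsection{Certifying an advantage}

For nonempty $S\subseteq V$, let $\adv(S)\in[0,\frac12]$ be the maximum, over orderings of $H[S]$, of the number of forward edges minus the number of backward edges, divided by $d|S|$. A \emph{packing} assigns weights $\w(S)\ge0$ to nonempty sets so that $\sum_{S\ni v}\w(S)\le1$ for every $v$. Sets of positive weight are \emph{pieces}. Put
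\[
\Gamma(\w)=\frac1N\sum_S\w(S)\,|S|\,\adv(S).
\]

\begin{lemma}\label{lem:sound}
For every packing $\w$, we have $\val_H\ge\frac12+\Gamma(\w)^2/4$.
\end{lemma}

\begin{proof}
Let $p=\Gamma(\w)/2$. Select each piece $S$ independently with probability $p\,\w(S)$, and order it optimally. From each selected piece, delete the vertices that lie in another selected piece. A given vertex is deleted with probability at most $p$, and this changes the forward-minus-backward count by at most $d$.

Arrange the resulting disjoint sets and the leftover vertices in a random order. The expected forward-minus-backward count is at least
\[
\sum_Sp\,\w(S)\,d|S|\,(\adv(S)-p)\ge dN\,\Gamma(\w)^2/4 .
\]
Since $2|E|\le dN$, the lemma follows.
\end{proof}

\subsection{Finding the certificate}

Let $A$ be the lazy random walk on $H$, ignoring directions: for $u\ne v$, the entry $A(u,v)$ is the number of edges between $u$ and $v$ divided by $2d$. The matrix $A$ is symmetric, stochastic, and positive semidefinite. Write $\partial S=\sum_{u\in S,v\notin S}A(u,v)$. An \emph{$(s,\phi)$-trap} is a nonempty set $S$ with $|S|\le s$ and $\partial S\le\phi|S|$.

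By the pigeonhole principle there is a scale $s$ at which traps cover a constant fraction of $V$, while traps of size $sN^{-\beta}$ cover far less. We cannot afford to read even one trap. Instead, a single filtering procedure (\S\ref{sec:walks}) is used twice. It gives access to a packing by trap-like pieces (\S\ref{sec:pieces}), and it suppresses the smaller traps. After the second step, every function that varies slowly along the edges of a typical piece is described by $N^{O(\beta)}$ coefficients (\S\ref{sec:predict}).

Knowing such functions does not immediately give an ordering. If a $\theta$ fraction of the edges cross between the intervals of a good ordering, we learn the intervals with error larger than $\theta$, and the errors can cancel the whole gain. In \S\ref{sec:order} we therefore maintain a distribution over positions for each vertex, and improve it by boosting. The radius on which a vertex's distribution depends grows with each round, so we can afford only a few rounds. The key step is to learn, for each vertex, a list of positions so short that $O((\log\log N)^2)$ rounds suffice.

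\paragraph{Conventions.}
``With overwhelming probability'' (w.o.p.) means with probability $1-N^{-\omega(1)}$. Each estimate is computed with fresh random bits when first requested, and is then stored. We may therefore treat it as a function fixed in advance on its whole domain, and assume that its error bound holds everywhere. Norms $\|\cdot\|$ are Euclidean or operator norms, and inner products are unnormalized.

\section{Procedures for random walks}\label{sec:walks}

In this section we give the two procedures used in the rest of the paper. Throughout, $\omega=(v_0,\dots,v_t)$ is a walk of $A$ from a uniformly random vertex, and $\iota$ is an independent uniform element of $[t]$. Put $\xi=N^{-4\beta}$.

\subsection{Sums over walks}

\begin{lemma}\label{lem:sums}
Let $1\le t=O(\log N)$, and let $\cF$ be a cheap randomized procedure that maps walks to $[0,1]$. There is a cheap procedure which, given $v$ and $z$, returns a nonnegative estimate of
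\[
\E\big[\cF(\omega)\,\one[v_t=z]\ \big|\ v_0=v\big]
\]
whose error is w.o.p.\ at most $\xi\,(A^t(v,z)+1/N)$.
\end{lemma}

The proof is in Appendix~\ref{sec:misc}. We write $\widehat A^t(v,z)$ for the estimate when $\cF\equiv1$.

\subsection{Filtering walks}\label{sec:filter}

Fix a length $t$ with $\ln N\le t=O(\log N)$, a set of pairs $\cP\subseteq V^2$ with a cheap membership test, and a constant $\lambda\in(0,1]$. Put $\Lambda=1+\lambda$ and $J=\lfloor\frac\beta{10}\ln N\rfloor$, so that $\Lambda^J\le N^{\beta/10}$. We gradually penalize vertices that lie on too many walks with endpoints in $\cP$.

For $0\le j\le J$ we define a randomized procedure $\Over_j(v)$ by recursion. A walk \emph{passes filter $j$} if it survives the following experiment. For each $i\in[t]$ independently, with probability $1/t$, make a fresh call to $\Over_j(v_i)$. The walk is discarded if any call returns $1$. The procedure $\Over_j(v)$ is:
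\begin{enumerate}[nosep]
\item Sample $\mathrm{Poisson}(\Lambda^j)$ independent walks conditioned on $v_\iota=v$. Keep those with $(v_0,v_t)\in\cP$.
\item For $i=0,\dots,j$: if at least $4^{j-i}$ walks remain, return $1$. Otherwise, if $i<j$, apply filter $i$ to the remaining walks.
\item Return $0$.
\end{enumerate}

If $C_j$ bounds the expected number of walks sampled by $\Over_j$, including its recursive calls, then we may take $C_j\le2^j+\sum_{i<j}4^{j-i}C_i$. By induction $C_j\le3\cdot10^j=O(N^\beta)$. So $\Over_j$ is cheap.

Let $b_j(v)=\Pr[\Over_j(v)=1]$, and define
\[
f_j(v)=\prod_{i<j}\Big(1-\frac{b_i(v)}t\Big),\qquad
\wt_j(\omega)=\one[(v_0,v_t)\in\cP]\prod_{i=1}^tf_j(v_i),\qquad
W_j=\E[\wt_j(\omega)].
\]
Thus $\wt_j(\omega)$ is the probability that $\omega$ is kept and passes filters $0,\dots,j-1$. Coins with bias $f_j(v)$ or $\wt_j(\omega)$ can be tossed cheaply.

The \emph{load} of $v$ is $\ell_j(v)=\Lambda^j\,\E[\wt_j(\omega)\mid v_\iota=v]$. Its average over $v$ is $\bar\ell_j=\Lambda^jW_j$. If $W_j>0$, let $Q_j$ be the law of $\omega$ reweighted by $\wt_j/W_j$. Then $Q_j[v_\iota=v]=\ell_j(v)/(N\bar\ell_j)$.

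\begin{lemma}\label{lem:dichotomy}
For every $\theta>0$, at least one of the following holds.
\begin{enumerate}[label=(\alph*),nosep]
\item $W_J\le\theta\Lambda^{-J}$ and $\E_v[1-f_J(v)]\le2\theta J/t$.
\item For some $j\le J$, we have $\bar\ell_j\ge\theta/2$ and $Q_j[\ell_j(v_\iota)>1]\le4\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Over_j(v)$ never stopped early, the number of walks remaining at stage $i$ would be Poisson with mean $\Lambda^{j-i}\ell_i(v)$. The last stage gives a lower bound on $b_j$, and Markov's inequality at every stage gives an upper bound:
\begin{equation}\label{eq:b}
1-e^{-\ell_j(v)}\le b_j(v)\le\sum_{i\le j}2^{i-j}\ell_i(v).
\end{equation}
Suppose $\bar\ell_j\le\theta$ for all $j\le J$. Then $\E_v[b_j(v)]\le2\theta$ for all $j$, and (a) follows.

Suppose not. If $\bar\ell_0>\theta$, then (b) holds with $j=0$, because $\ell_0\le1$. Otherwise choose $j$ with $\bar\ell_j\le\theta<\bar\ell_{j+1}$. We have $\prod_i(1-b_j(v_i)/t)\le1-\frac1{2t}\sum_ib_j(v_i)$. Also $b_j\ge\frac12$ wherever $\ell_j>1$, by \eqref{eq:b}. Hence
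\[
\bar\ell_{j+1}\le\Lambda\bar\ell_j\Big(1-\tfrac14Q_j[\ell_j(v_\iota)>1]\Big).
\]
This gives both parts of (b).
\end{proof}

\section{Sampling pieces}\label{sec:pieces}

In this section we turn the existence of many traps into a packing that we can sample from. A distribution on $S$ is \emph{near-uniform} if it gives each element probability $(1\pm o(1))/|S|$.

\begin{proposition}\label{prop:pack}
Let $\lambda\in(0,\frac1{10}]$ be a constant, let $1\le s\le N$, and put $\phi=\beta\lambda^3/4000$. There are random packings $\w_0,\dots,\w_J$ for which the following hold w.o.p.
\begin{enumerate}[label=(\roman*)]
\item Every piece has size at most $2sN^{3\beta}$.
\item A cheap procedure $\Draw_j$ returns each piece $S$ with probability $(3\pm o(1))N^{-1-\beta}\,\w_j(S)|S|$, and otherwise returns nothing. The piece is given by a cheap membership test and a cheap near-uniform sampler.
\item Suppose disjoint $(s,\phi)$-traps cover at least $\zeta N$ vertices, for a constant $\zeta>0$. Then for some $j$,
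\[
\sum_S\w_j(S)|S|\ge\frac{\lambda\zeta}{1200}N
\qquad\text{and}\qquad
\sum_S\w_j(S)\,\partial S\le13\lambda\sum_S\w_j(S)|S|.
\]
\end{enumerate}
\end{proposition}

Let $t$ be the least even integer that is at least $\lambda^{-2}\ln N$. We apply \S\ref{sec:filter} with
\[
\cP=\{(v,z):\widehat A^t(v,z)\ge N^{-\beta}/s\}.
\]
Each $v$ is the first element of at most $2sN^\beta$ pairs in $\cP$. Pairs outside $\cP$ have $A^t(v,z)\le2N^{-\beta}/s$.

\begin{proof}[Proof of (i) and (ii)]
Fix $j$. Let $\bar A=\frac1t\sum_{i=1}^tA^i$, and let $\tilde A=\frac1t\sum_{i=1}^t\widehat A^i$ be its estimate. Define
\[
g_w(v)=\Lambda^j\,\E\big[\wt_j(\omega)\,\one[v_\iota=v]\ \big|\ v_0=w\big].
\]
Then $\sum_wg_w(v)=\ell_j(v)$, and $g/(N\bar\ell_j)$ is the law of $(v_0,v_\iota)$ under $Q_j$.

Apply Lemma~\ref{lem:sums} at each length $i\le t$, with an $\cF$ that extends the walk at random to length $t$ and tosses a coin of bias $\wt_j$. This gives an estimate $\hat g$ with error at most $\xi\Lambda^j(\bar A(w,v)+1/N)$. In particular $\sum_w|\hat g_w(v)-g_w(v)|=o(1)$ for every $v$. Plain sampling gives an estimate $\hat\ell$ of $\ell_j$ with error at most $\frac12$. Put $\sigma=N^{-3\beta}/s$ and
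\[
h_w(v)=\hat g_w(v)\cdot\one\big[\hat\ell(v)\le\tfrac32\big]\cdot\one\big[\tilde A(w,v)\ge\sigma\big].
\]
Then $\sum_wh_w(v)\le3$. Wherever $h_w(v)>0$, we have $\bar A(w,v)=(1\pm o(1))\tilde A(w,v)$ and $h_w(v)\le N^\beta\tilde A(w,v)$.

For $a>0$, let $S_{w,a}=\{v:h_w(v)>a\}$. This set has size at most $2/\sigma$, and membership in it is cheap. To sample from it, draw $v\sim\bar A(w,\cdot)$. If $v\in S_{w,a}$, keep it with probability $aN^{-\beta}/\tilde A(w,v)$. Each element of $S_{w,a}$ is produced with probability $(1\pm o(1))aN^{-\beta}$.

Estimate the success probability of this sampler to within $N^{-2\beta}/4$, and call $(w,a)$ \emph{usable} if the estimate is at least $N^{-2\beta}/2$. For usable pairs, repeating the sampler until it succeeds is cheap. Every pair with $a|S_{w,a}|\ge N^{-\beta}$ is usable. Hence
\begin{equation}\label{eq:unusable}
\sum_w\int_{\text{unusable}}|S_{w,a}|\,da\le N\int_0^{2N^\beta}\min\{N,N^{-\beta}/a\}\,da=o(N).
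\end{equation}

Let $\w_j(S)$ be one third of the total measure of the usable pairs $(w,a)$ with $S_{w,a}=S$. This is a packing, because $\sum_wh_w(v)\le3$. The procedure $\Draw_j$ picks $w$ uniformly, $v\sim\bar A(w,\cdot)$, and $a$ uniformly in $[0,N^\beta\tilde A(w,v)]$. It returns $S_{w,a}$ if $a<h_w(v)$ and $(w,a)$ is usable. A usable pair is returned with density $(1\pm o(1))N^{-1-\beta}|S_{w,a}|$, as required.
\end{proof}

\begin{proof}[Proof of (iii)]
Apply Lemma~\ref{lem:dichotomy} with $\theta=\lambda\zeta/100$.

\emph{Step 1: alternative (a) fails.}
Suppose it holds. Let $U$ be the union of the traps. Let $B_U(u,v)=f_J(u)A(u,v)f_J(v)$ if $u$ and $v$ lie in the same trap, and $0$ otherwise. Then $\langle\one,B_U\one\rangle\ge(1-x)|U|$, where
\[
x=\phi+\frac{4\theta J}{\zeta t}\le\frac{\lambda J}{20t}.
\]
Since $t$ is even, Jensen's inequality for the spectral measure of $\one_U$ gives
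\[
\langle\one,B_U^t\one\rangle\ge(1-x)^t|U|\ge\zeta Ne^{-\lambda J/10}.
\]
Walks that stay in one trap and have $(v_0,v_t)\notin\cP$ have total probability at most $2N^{-\beta}$. So $W_J\ge\zeta e^{-\lambda J/10}-2N^{-\beta}$. This exceeds $e^{-\lambda J/2}\ge\Lambda^{-J}$, which contradicts (a).

We may therefore fix $j$ as in (b). Note that $W_j=\Omega(N^{-\beta/10})$.

\emph{Step 2: $g$ varies slowly.}
Under $Q_j$, let $\pi_i(w,v)$ be the law of $(v_0,v_i)$, and let $\pi_i'(w,u,v)$ be the law of $(v_0,v_{i-1},v_i)$. Put
\[
a_i=\mathrm{KL}\big(\pi_i'\ \big\|\ \pi_{i-1}(w,u)A(u,v)\big),\qquad
a_i'=\mathrm{KL}\big(\pi_i'\ \big\|\ \pi_i(w,v)A(u,v)\big).
\]
The relative entropy of $Q_j$ with respect to the law of $\omega$ is at most $\ln(1/W_j)\le\ln N$. By the chain rule and convexity, $\sum_ia_i\le\ln N$. Moreover $a_i'-a_i$ is the entropy of $\pi_i$ minus the entropy of $\pi_{i-1}$. These differences telescope, so $\sum_ia_i'\le2\ln N$. By Pinsker's inequality,
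\[
\frac1t\sum_{i=1}^t\sum_{w,u,v}A(u,v)\,|\pi_{i-1}(w,u)-\pi_i(w,v)|\le4\sqrt{\frac{\ln N}t}\le4\lambda.
\]
The averages of $\pi_0,\dots,\pi_{t-1}$ and of $\pi_1,\dots,\pi_t$ are within $2/t$ in $\ell_1$. Therefore
\[
\sum_{w,u,v}A(u,v)\,|g_w(u)-g_w(v)|\le(4\lambda+o(1))N\bar\ell_j .
\]

\emph{Step 3: $h$ is close to $g$.}
By (b), the condition on $\hat\ell$ removes at most a $4\lambda$ fraction of the mass of $g$. If $\tilde A(w,v)<\sigma$, then $A^i(w,v)\le2t\sigma$ for all $i\in[t]$. Since $A$ is doubly stochastic,
\[
\Pr\big[\tilde A(v_0,v_\iota)<\sigma\text{ and }(v_0,v_t)\in\cP\big]\le2t\sigma\cdot2sN^\beta=o(W_j).
\]
So $\sum_{w,v}|h_w(v)-g_w(v)|\le(4\lambda+o(1))N\bar\ell_j$. Integrating over level sets and using \eqref{eq:unusable}, we get
\[
3\sum_S\w_j(S)|S|\ge\frac{N\bar\ell_j}2,\qquad
3\sum_S\w_j(S)\,\partial S\le\frac12\sum_{w,u,v}A(u,v)|h_w(u)-h_w(v)|\le(6\lambda+o(1))N\bar\ell_j .
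\]
Since $\bar\ell_j\ge\lambda\zeta/200$, both claims follow.
\end{proof}

\section{Predicting slowly varying functions}\label{sec:predict}

Throughout this section and the next, fix a constant $\phi'\in(0,1)$ and a size $s'\in[N^{3\beta},N]$. Let $t=\lceil8\phi'^{-2}\ln N\rceil$. Choose positive constants, depending only on $\phi'$ and $\beta$, as follows:
\begin{itemize}[nosep]
\item $\kappa\le\frac18$, so small that $[t]$ has at most $N^{\beta/4}$ subsets of size at most $\kappa t$;
\item $c=\kappa\beta/1600$;
\item $\tau<1$, so small that $(1-\tau)^{-t}\le N^{c/4}$.
\end{itemize}
We apply \S\ref{sec:filter} afresh, with $\lambda=\kappa/16$ and
\[
\cP=\{(v,z):\widehat A^t(v,z)\ge N^\beta/s'\}.
\]
Each $v$ is the first element of at most $2s'N^{-\beta}$ pairs in $\cP$. Pairs outside $\cP$ have $A^t(v,z)\le2N^\beta/s'$. Write $f=f_J$ and $e(v)=\E[\wt_J(\omega)\mid v_0=v]$.

\subsection{Suppressing small traps}

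\begin{lemma}\label{lem:cover}
Suppose a set $Z$ of size at most $\zeta'N$ meets every $(s',\phi')$-trap, where $\zeta'>0$ is a constant. Then $\E_v[1-f(v)]\le16\zeta'/\kappa$ and $\E_v[e(v)]\le N^{-3c}$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:mix}
\Pr\big[(v_0,v_t)\in\cP\text{, and }v_i\in Z\text{ for at most }\kappa t\text{ indices }i\in[t]\big]\le N^{-\beta/2}.
\end{equation}
Fix $v_0$ and the set $Y\subseteq[t]$ of indices at which the walk is to lie in $Z$, where $|Y|\le\kappa t$. Let $p_0$ be the point mass at $v_0$. Obtain $p_i$ from $Ap_{i-1}$ by first deleting the entries that are inconsistent with $Y$, and then deleting the entries below $2/s'$. Since $A$ is doubly stochastic, mass deleted in the second way contributes at most $2t/s'$ to any endpoint.

Suppose $i\ge2$ and neither $i-1$ nor $i$ is in $Y$. Then the supports of $p_{i-1}$ and $p_i$ lie in one set of size at most $s'$ that avoids $Z$, and hence contains no trap. By the local form of Cheeger's inequality, the corresponding principal submatrix of $A$ has norm at most $1-\phi'^2/2$. So $\|p_i\|\le(1-\phi'^2/2)\|p_{i-1}\|$. There are at least $t/2$ such indices, and the norm never increases. Thus $\|p_t\|\le N^{-2}$.

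Each endpoint is therefore reached in a way consistent with $Y$ with probability at most $3t/s'$. Summing over at most $N^{\beta/4}$ sets $Y$ and $2s'N^{-\beta}$ endpoints gives \eqref{eq:mix}.

Now apply Lemma~\ref{lem:dichotomy} with $\theta=8\zeta'/\kappa$. Suppose (b) holds. Then $W_j=\Omega(N^{-\beta/10})$, so \eqref{eq:mix} gives $Q_j[v_\iota\in Z]\ge\kappa-o(1)$. But (b) also gives $Q_j[v_\iota\in Z]\le4\lambda+\zeta'/\bar\ell_j\le\kappa/2$, a contradiction. So (a) holds. This proves the lemma, because $J\le t$ and $\E_v[e(v)]=W_J\le\theta\Lambda^{-J}\le N^{-3c}$.
\end{proof}

\subsection{Predictors}

For $S\subseteq V$, let $B$ be the $S\times S$ matrix $B(u,v)=f(u)A(u,v)f(v)$. It is positive semidefinite, its entries are nonnegative, and its row sums are at most $1$. Note that
\begin{equation}\label{eq:heavy}
\sum_{z:(v,z)\in\cP}B^t(v,z)\le e(v).
\end{equation}
Let $\Pi$ be the projection onto the eigenvectors of $B$ with eigenvalue at least $1-\tau$. Put $\eta=c_0\tau^{18}$, where $c_0\le\frac1{20}$ is a small absolute constant fixed in Lemma~\ref{lem:boost}.

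\begin{definition}
A set $S$ is \emph{good} if $|S|\le2s'N^{4\beta}$, $\E_{v\in S}[e(v)]\le N^{-2c}$, $\langle\one,B\one\rangle\ge(1-\eta)|S|$, and $H[S]$ has an ordering with at most $\eta d|S|$ backward edges.
\end{definition}

Suppose $S$ has a cheap membership test and a cheap near-uniform sampler. For $v,z\in S$, let $M(v,z)=0$ if $(v,z)\in\cP$. Otherwise let $M(v,z)$ be the estimate of $B^t(v,z)$ given by Lemma~\ref{lem:sums}. Draw $k=\lceil N^{20\beta}\rceil$ near-uniform samples $z_1,\dots,z_k$ from $S$. A \emph{predictor} is a function
\[
\hat y(v)=\sum_{j=1}^ka_jM(v,z_j),\qquad a_j\in N^{-3}\mathbb Z,\quad|a_j|\le N^2 .
\]
There are $\exp(N^{O(\beta)})$ predictors. One cheap computation evaluates all of them at a given vertex.

\begin{lemma}\label{lem:predict}
Let $S$ be good, and let $X=\{v\in S:e(v)>N^{-c}\}$, so that $|X|\le N^{-c}|S|$. With probability $1-o(1)$, every $y\in[-1,1]^S$ has a predictor $\hat y$ with
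\[
\big\|(\Pi y-\hat y)\,\one_{S\setminus X}\big\|\le N^{-c/5}\|y\|+1/N .
\]
\end{lemma}

\begin{proof}
The squared norm of a matrix is at most the product of its largest absolute row sum and its largest absolute column sum. Apply this separately to the estimation errors and, using \eqref{eq:heavy}, to the entries in $\cP$. It shows that the rows of $B^t-M$ outside $X$ form a matrix of norm at most $2\xi+N^{-c/2}$.

Each column $M_z$ of $M$ has entries at most $3N^\beta/s'$ and sum at most $2$. Hence $2|S|\,\|M_z\|^2\le24N^{5\beta}$. Let $C$ be the matrix with columns $\sqrt{2|S|/k}\,M_{z_j}$. Then $\E[CC^\top]\succeq MM^\top$. By independence,
\[
\E\big\|CC^\top-\E[CC^\top]\big\|_F^2\le(24N^{5\beta})^2/k=O(N^{-10\beta}).
\]
So $MM^\top\preceq CC^\top+N^{-2\beta}\,\mathrm{Id}$ with probability $1-o(1)$. In that case $M=[\,C\ \ N^{-\beta}\mathrm{Id}\,]\,K$ for some matrix $K$ with $\|K\|\le1$.

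Write $\Pi y=B^ty'$, where $\|y'\|\le N^{c/4}\|y\|$. Then $My'=Ca+N^{-\beta}b$ for vectors $a,b$ of norm at most $\|y'\|$. Outside $X$, the vector $\Pi y-Ca$ has norm at most
\[
(2\xi+N^{-c/2}+N^{-\beta})\,N^{c/4}\|y\|\le N^{-c/5}\|y\|.
\]
The coefficients of the columns $M_{z_j}$ in $Ca$ are at most $N^2$ in magnitude. Rounding them to $N^{-3}\mathbb Z$ changes $Ca$ by at most $2kN^{-3}\le1/N$.
\end{proof}

\section{Ordering a good piece}\label{sec:order}

In this section we prove the following.

\begin{proposition}\label{prop:est}
There is a cheap procedure $\Est$ which, given a cheap membership test and a cheap near-uniform sampler for a set $S$, returns a number in $[0,1]$. For every $S$, w.o.p.\ $\Est(S)\le\adv(S)+o(1)$. If $S$ is good, then $\Est(S)\ge\eta/2$ with probability $1-o(1)$.
\end{proposition}

We write $\E_v$ for the average over $S$. We write $\E_e$ for $\frac1{d|S|}$ times the sum over the edges $e=(u\to v)$ of $H[S]$; this has total mass at most $\frac12$. Distances are measured in $H[S]$, ignoring directions.

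\subsection{Hypotheses}

Let $q$ be the power of two in $[4N^{6\beta},8N^{6\beta})$. We call the elements of $[q]$ \emph{positions}. For a dyadic interval $I\subseteq[q]$ of length at least two, $\mathrm{mid}(I)$ is the first position in its right half. Put
\[
r=\lceil(\ln\ln N)^2\rceil,\qquad\gamma=(1-\tau)^{r/2},\qquad R=\lceil1/\eta\rceil .
\]
Note that $\gamma=N^{-o(1)}$ and $\gamma\log N\to0$.

A hypothesis will be a family $\mu=(\mu_v)_{v\in S}$ of distributions on $[q]$. Its advantage is
\[
\adv(\mu)=\E_e\ \E_{a\sim\mu_u,\,b\sim\mu_v}[\mathrm{sign}(b-a)].
\]
Sampling positions independently and breaking ties at random shows that $\adv(\mu)\le\adv(S)$.

Let $F_v:\{0,\dots,q\}\to[0,1]$ be the distribution function of $\mu_v$. A \emph{quantile} is a pair $\chi=(p,\varsigma)\in(0,1)\times\{0,1\}$, and we put
\[
a_v(\chi)=\min\{a:F_v(a)\ge p\}-\varsigma .
\]
A random quantile is uniformly distributed. Hypotheses are built in two stages.

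\paragraph{Lists.}
Choose a predictor $\hat y_I$ for each dyadic interval $I$ of length at least two. Let
\[
L(v)=\{\mathrm{mid}(I):\hat y_I(v)\ge\gamma/2\},
\]
except that $L(v)=\emptyset$ if this set has more than $\gamma^{-2}$ elements. Let $L_i(v)$ consist of the position $1$ and all the lists $L(u)$ with $u$ within distance $i$ of $v$. Initially, $\mu_v$ is uniform on $L_R(v)$.

\paragraph{Updates.}
A \emph{test} is a family of functions $\psi_v:[q]\to[-1,1]$. Updating by $\psi$ multiplies each $\mu_v(b)$ by $e^{\eta\psi_v(b)}$ and renormalizes. Given a possibly random threshold $a_e$ for each edge of $H[S]$, the associated \emph{edge tests} are
\[
\psi_v(b)=\pm\frac1d\Big(\sum_{e\text{ out of }v}\Pr[b\le a_e]-\sum_{e\text{ into }v}\Pr[b\le a_e]\Big).
\]
The following tests are allowed. All of them depend on the current $\mu$.
\begin{enumerate}[label=(T\arabic*),nosep]
\item The edge tests in which $a_{u\to v}$ is the least maximizer of $F_v-F_u$.
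\item The edge tests in which $a_{u\to v}=a_u(\chi)$ for a random quantile $\chi$.
\item $\psi_v(b)=\mathrm{clip}(\hat y(v))\,\one[b\le a_v(\chi)]$, for any fixed quantile $\chi$ and any predictor $\hat y$. Here $\mathrm{clip}$ is the projection onto $[-1,1]$.
\end{enumerate}
A \emph{hypothesis} is any $\mu$ obtained from a choice of lists by at most
\[
T=\big\lceil2\eta^{-2}\ln\big(1+(d+1)^R\gamma^{-2}\big)\big\rceil=O(r)
\]
allowed updates.

\medskip
For the next two lemmas, assume that $S$ is good and that the conclusion of Lemma~\ref{lem:predict} holds. Cut the ordering from the definition of a good set into $q$ consecutive, possibly empty, blocks of size at most $\lceil|S|/q\rceil\le s'N^{-2\beta}$. Let $x_v\in[q]$ be the block of $v$. An edge $u\to v$ is \emph{split} if $x_u<a\le x_v$ for some $a\in L(u)\cup L(v)$.

\begin{lemma}\label{lem:lists}
The lists can be chosen so that $\E_e\,\one[e\text{ is split}]\ge\tau/8$.
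\end{lemma}

\begin{lemma}\label{lem:boost}
Some hypothesis $\mu$ has $\adv(\mu)>\eta$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:est}]
For a given $\mu$, the vector $(a_v(\chi))_{v\in S}$ takes only $O(qN)$ values as $\chi$ varies. So for any $S$ there are $\exp(N^{O(\beta)})$ hypotheses.

Write $\adv(\mu)$ as the average over $u\in S$ of the contribution of the edges out of $u$. This contribution lies in $[-1,1]$. For all hypotheses at once, it is determined by the ball of radius $R+T+1$ around $u$ and by the values $M(\cdot,z_j)$ on that ball. The ball has $(d+1)^{O(r)}=N^{o(1)}$ vertices, so these data are cheap to obtain.

Take $N^{O(\beta)}$ fresh near-uniform samples $u$. By Hoeffding's inequality and a union bound, w.o.p.\ they estimate every $\adv(\mu)$ to within $o(1)$. Let $\Est(S)$ be the largest estimate, or $0$ if that is larger. The two claims follow from $\adv(\mu)\le\adv(S)$ and from Lemma~\ref{lem:boost}.
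\end{proof}

\subsection{Short lists split many edges}

\begin{proof}[Proof of Lemma~\ref{lem:lists}]
For $I\subseteq[q]$, let $\one_I$ be the indicator of $\{v:x_v\in I\}$. When $x_u\ne x_v$, let $I(u,v)$ be the smallest dyadic interval that contains both positions. Call such a pair \emph{long} if $B^r\one_{I(u,v)}$ is at least $\gamma$ at $u$ or at $v$. Let $\alpha=\E_e\,\one[e\text{ is long}]$.

\emph{Many edges are long.}
Let $B'$ be $B$ with the entries of long pairs set to zero. Then $\langle\one,B'\one\rangle\ge(1-\eta-\alpha)|S|$. By Jensen's inequality,
\begin{equation}\label{eq:lower}
\langle\one,B'^{2r}\one\rangle\ge(1-\eta-\alpha)^{2r}|S| .
\end{equation}
The left side is a weighted count of walks of length $2r$. We bound it from above in two parts.

First consider walks that stay in a single block. By \eqref{eq:heavy} and the bound on pairs outside $\cP$,
\[
\sum_{a\in[q]}\langle\one_{\{a\}},B^t\one_{\{a\}}\rangle\le(2N^{-\beta}+N^{-2c})|S|\le(1-\tau)^t|S| .
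\]
After division by $|S|$, the left side is the $t$-th moment of a probability measure on $[0,1]$. Since $2r\le t$, the same sum with $B^{2r}$ in place of $B^t$ is at most $(1-\tau)^{2r}|S|\le\gamma|S|$.

Now consider any other walk, and let $I$ be the smallest dyadic interval that contains all its positions. Some step $(u,v)$ passes between the two halves of $I$, and then $I(u,v)=I$. On one side of this step the walk continues for at least $r$ steps, all inside $I$. The pair is not long, so these continuations have total weight less than $\gamma$. Summing over the $2r$ places where the step can occur, such walks have total weight at most $2r\gamma|S|$.

Comparing with \eqref{eq:lower} and taking $2r$-th roots gives $1-\eta-\alpha\le(1-\tau)^{1/4}+o(1)$. Hence $\alpha\ge\tau/4-\eta-o(1)$.

\emph{Most long edges are split.}
Let $\hat y_I$ be the predictor for $y=B^r\one_I$, taking $\hat y_I=0$ if $\one_I=0$. We have $\|y-\Pi y\|\le\gamma^2\|\one_I\|$. So outside $X$, the error $\hat y_I-B^r\one_I$ has norm at most $2\gamma^2\|\one_I\|$. Summed over all $I$, the squared errors total $O(\gamma^4|S|\log q)$.

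It follows that all but $|X|+O(\gamma^2|S|\log q)=o(|S|)$ vertices $v$ have error at most $\gamma/4$ for every $I$. At such a vertex, at most $4/\gamma$ intervals of each length are listed, so the list is not discarded. It contains $\mathrm{mid}(I)$ whenever $B^r\one_I(v)\ge\gamma$. Thus every long forward edge between two such vertices is split. These edges have mass at least $\alpha-\eta-o(1)\ge\tau/8$.
\end{proof}

\subsection{Boosting}

We need three facts about quantiles, which are proved in Appendix~\ref{sec:misc}.

\begin{proposition}\label{prop:quantile}
Let $G$ be the distribution function of any distribution on $[q]$, and let $\chi$ be a random quantile. Then:
\begin{enumerate}[label=(\roman*),nosep]
\item $\|G-F_v\|_\infty^2\le4\,\E_\chi\big|(G-F_v)(a_v(\chi))\big|$.
\item $\E_\chi\big|G(a_u(\chi))-G(a_v(\chi))\big|\le\|F_u-F_v\|_\infty$.
\item $\E_{a\sim\mu_u,\,b\sim\mu_v}[\mathrm{sign}(b-a)]=2\,\E_\chi\big[(F_u-F_v)(a_u(\chi))\big]$.
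\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
Use the lists from Lemma~\ref{lem:lists}. All implied constants in this proof are absolute.

\emph{Step 1: a target supported on the lists.}
Let $x_v^i=\max\{a\in L_i(v):a\le x_v\}$. Let $\nu_v$ be the law of $x_v^i$ for a uniform $i\in[R]$, and let $G_v$ be its distribution function. Consider an edge $u\to v$ with $x_u\le x_v$. Since $L_i(u)\subseteq L_{i+1}(v)$, we have $x_u^i\le x_v^{i+1}$, and hence $G_v\le G_u+1/R$. The other edges are backward. Therefore
\begin{equation}\label{eq:dom}
\E_e\max_a\,(G_v-G_u)(a)\le2\eta .
\end{equation}
If the edge is split by $a$, then $x_u^i<a\le x_v^i$ for all $i\in[R]$. So split edges have $\|G_u-G_v\|_\infty=1$.

\emph{Step 2: a hypothesis that passes every test.}
Say that $\mu$ \emph{fails} $\psi$ if $\E_v\big[\E_{\nu_v}\psi_v-\E_{\mu_v}\psi_v\big]>\eta$. By Hoeffding's lemma, updating by a failed test lowers $\E_v\,\mathrm{KL}(\nu_v\|\mu_v)$ by more than $\eta^2/2$. This quantity is nonnegative, and initially it is at most $\max_v\ln|L_R(v)|\le T\eta^2/2$. So some hypothesis $\mu$ fails no allowed test. Suppose, for a contradiction, that $\adv(\mu)\le\eta$.

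\emph{Step 3: $\mu$ varies slowly.}
Passing the edge tests with thresholds $a_e$ means that
\[
\big|\E_e[(G_u-G_v)(a_e)]-\E_e[(F_u-F_v)(a_e)]\big|\le\eta .
\]
By (T1) and \eqref{eq:dom}, $\E_e\max_a(F_v-F_u)(a)\le3\eta$. By Proposition~\ref{prop:quantile}(iii), $\E_{e,\chi}[(F_u-F_v)(a_u(\chi))]\le\eta/2$. By (T2), the same expectation for $G$ is at most $3\eta/2$. Using $|x|=x+2\max\{-x,0\}$, we obtain
\begin{equation}\label{eq:abs}
\E_{e,\chi}\big|(F_u-F_v)(a_u(\chi))\big|\le7\eta,\qquad
\E_{e,\chi}\big|(G_u-G_v)(a_u(\chi))\big|\le7\eta .
\end{equation}
Proposition~\ref{prop:quantile}(i) now gives
\begin{equation}\label{eq:smooth}
\E_e\|F_u-F_v\|_\infty=O(\sqrt\eta).
\end{equation}

\emph{Step 4: $\mu$ is close to the target.}
Define $y^\chi\in[-1,1]^S$ by $y_v^\chi=(G_v-F_v)(a_v(\chi))$. Compare both $y_u^\chi$ and $y_v^\chi$ with $(G_v-F_v)(a_u(\chi))$. The first comparison is controlled by \eqref{eq:abs}, and the second by Proposition~\ref{prop:quantile}(ii) and \eqref{eq:smooth}. This gives $\E_{e,\chi}|y_u^\chi-y_v^\chi|=O(\sqrt\eta)$.

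For every $y\in[-1,1]^S$,
\begin{align*}
\tau\|y-\Pi y\|^2\le\langle y,(\mathrm{Id}-B)y\rangle
&=\sum_v\big(1-(B\one)_v\big)y_v^2+\frac12\sum_{u,v}B(u,v)(y_u-y_v)^2\\
&\le\big(\eta+\E_e|y_u-y_v|\big)\,|S| .
\end{align*}
So $\E_\chi\|y^\chi-\Pi y^\chi\|^2=O(\sqrt\eta/\tau)\,|S|$.

Let $\hat y^\chi$ be the predictor for $y^\chi$. Passing (T3) means that $\E_v[\mathrm{clip}(\hat y^\chi(v))\,y_v^\chi]\le\eta$. By Lemma~\ref{lem:predict},
\[
\E_v[(y_v^\chi)^2]\le\eta+\E_v\big|y_v^\chi-\mathrm{clip}(\hat y^\chi(v))\big|\le\eta+\frac{\|y^\chi-\Pi y^\chi\|}{\sqrt{|S|}}+o(1).
\]
Averaging over $\chi$ gives $\E_{v,\chi}[(y_v^\chi)^2]=O(\eta^{1/4}\tau^{-1/2})$. By Proposition~\ref{prop:quantile}(i),
\[
\E_v\|G_v-F_v\|_\infty=O(\eta^{1/16}\tau^{-1/8})=O(c_0^{1/16}\tau).
\]

\emph{Step 5: the contradiction.}
Combining this with \eqref{eq:smooth} gives $\E_e\|G_u-G_v\|_\infty=O(c_0^{1/16}\tau)$. But the split edges alone contribute at least $\tau/8$. This is impossible when $c_0$ is small enough.
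\end{proof}

\section{Choosing the scale: Proving Theorem~\ref{thm:tester}}

\paragraph{Parameters.}
For $3\le i\le1/\beta$, let $s_i=N^{i\beta}$. We first choose constants in increasing order of $i$. Put $\eta_3=\frac1{100}$. Given $\eta_i$, put
\[
\lambda_i=\eta_i/1000,\qquad\phi_i=\beta\lambda_i^3/4000 .
\]
For $i>3$, let $\kappa_i,c_i,\eta_i$ be the constants of \S\ref{sec:predict} for $\phi'=\phi_{i-1}$. Next we choose constants in decreasing order of $i$:
\[
\zeta_{1/\beta}=1,\qquad\rho_i=\lambda_i\zeta_i/1200,\qquad\zeta_{i-1}=\kappa_i\rho_i\eta_i/1000\quad(i>3).
\]
Finally, put $\Gamma_0=\min_i\rho_i\eta_i/10$ and $\epsilon=\Gamma_0^2/100$.

\paragraph{The algorithm.}
Let $\w_{i,j}$ and $\Draw_{i,j}$ be given by Proposition~\ref{prop:pack} with $s=s_i$ and $\lambda=\lambda_i$. For $i>3$, let $\Est_i$ be given by Proposition~\ref{prop:est} with $s'=s_{i-1}$ and $\phi'=\phi_{i-1}$. Pieces at scale $3$ have at most $2N^{6\beta}$ vertices. So we let $\Est_3$ list the whole piece, by drawing $\lceil N^{7\beta}\rceil$ samples, and compute $\adv(S)$ exactly.

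For each pair $(i,j)$, run $\lceil N^{2\beta}\rceil$ trials. A trial scores $\frac13N^\beta\,\Est_i(S)$ if $\Draw_{i,j}$ returns a piece $S$, and $0$ otherwise. Accept if the average score of some pair is at least $2\Gamma_0$.

This procedure is cheap. Each average has variance $O(N^{-\beta})$, and there are $O(\log N)$ pairs. So with probability $1-o(1)$, every average is within $o(1)$ of its mean.

\paragraph{Soundness.}
The mean score for $(i,j)$ is at most $\Gamma(\w_{i,j})+o(1)$. If $\val_H\le\frac12+\epsilon$, Lemma~\ref{lem:sound} gives $\Gamma(\w_{i,j})\le\Gamma_0$ for every pair. So the algorithm rejects.

\paragraph{Completeness.}
Suppose $\val_H\ge1-\epsilon$, and fix an optimal ordering. Let $\mathrm{bad}(v)$ be the number of backward edges at $v$, plus $d-\deg(v)$, all divided by $d$. Its average over $V$ is at most $2\epsilon$.

Let $i$ be the least index for which disjoint $(s_i,\phi_i)$-traps cover at least $\zeta_iN$ vertices. Such an index exists, because $V$ itself is a trap at the top scale. Take $j$ from Proposition~\ref{prop:pack}(iii), and draw a piece $S$ with probability proportional to $\w_{i,j}(S)|S|$. Then $\E[\partial S/|S|]\le13\lambda_i$. Since $\w_{i,j}$ is a packing and $\sum_S\w_{i,j}(S)|S|\ge\rho_iN$, every function $\varphi\ge0$ on $V$ satisfies
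\begin{equation}\label{eq:transfer}
\E_S\,\E_{v\in S}[\varphi(v)]\le\E_{v\in V}[\varphi(v)]/\rho_i .
\end{equation}

If $i>3$, let $Z$ be the union of a maximal family of disjoint $(s_{i-1},\phi_{i-1})$-traps. It meets every such trap, and $|Z|<\zeta_{i-1}N$ by the choice of $i$. So Lemma~\ref{lem:cover} applies to the functions $f$ and $e$ used by $\Est_i$. If $i=3$, put $f\equiv1$. In both cases \eqref{eq:transfer} gives
\[
\E_S\Big[\frac{\partial S}{|S|}+2\,\E_{v\in S}[1-f(v)]+\E_{v\in S}[\mathrm{bad}(v)]\Big]\le\frac{13+32+2}{1000}\,\eta_i<\frac{\eta_i}{20}.
\]
So the bracketed quantity is at most $\eta_i$ with probability at least $0.95$. Suppose this happens.
\begin{itemize}
\item If $i=3$, counting the edges inside $S$ gives $\adv(S)\ge\frac12-2\eta_3\ge\eta_3$.
\item If $i>3$, then $\langle\one,B\one\rangle\ge|S|-\partial S-2\sum_{v\in S}(1-f(v))\ge(1-\eta_i)|S|$, and $H[S]$ has at most $\eta_id|S|$ backward edges. Also $|S|\le2s_{i-1}N^{4\beta}$. By Lemma~\ref{lem:cover} and \eqref{eq:transfer}, the remaining condition $\E_{v\in S}[e(v)]\le N^{-2c_i}$ fails with probability $o(1)$. Otherwise $S$ is good.
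\end{itemize}
Thus $\Est_i(S)\ge\eta_i/2$ with probability at least $0.9$. By Proposition~\ref{prop:pack}(ii), the mean score for $(i,j)$ is at least $(0.45-o(1))\rho_i\eta_i\ge4\Gamma_0$. So the algorithm accepts. \qed

\section*{Discussion}

The least exponent of passes times space at which \MAS{} admits a nontrivial approximation is $\frac12$, in the sense of an infimum. Just above that point, streaming algorithms reach ratios that are hard for polynomial time. The exhaustive searches inside the procedures $\Est_i$ are what make this possible.

Three questions remain. Our $\epsilon$ decreases very quickly with $\delta$, and we do not know the best ratio achievable in sublinear space. The recursion in $\Over_j$ is sequential, and we do not know whether $\mathrm{polylog}(n)$ passes suffice. Finally, it is open which other ordering CSPs, such as betweenness, become approximable in this regime.

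\appendix
\section{Miscellaneous technical proofs}\label{sec:misc}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
Put $K=\lceil n\ln n\rceil$, $N=K+n$, and $d_0=\ln^2n$. Give each vertex $v$ of $\Psi$ exactly $k_v=\lceil K\deg(v)/2m\rceil$ copies, and add isolated vertices to reach a total of $N$. For each edge $u\to v$ of $\Psi$, and each copy of $u$ and copy of $v$, insert independently a Poisson number of edges from the first copy to the second, with mean $d_0K/(2mk_uk_v)$.

Every degree in $H$ is Poisson with mean at most $d_0$, and $|E|$ is Poisson with mean $d_0K/2$. So w.o.p.\ $H$ is nearly regular with $d=\lceil d_0+d_0^{0.9}\rceil$.

The graph weighted by the Poisson means has value exactly $\val_\Psi$. For one inequality, place the copies of each vertex consecutively. For the other, keep one random copy of each vertex. For a fixed ordering of $H$, the number of forward edges is Poisson. It deviates from its mean by $d_0K/\ln^{1/4}n$ with probability $\exp(-\Omega(K\ln^{3/2}n))$. A union bound over the $N!$ orderings gives $\val_H=\val_\Psi\pm o(1)$.

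We generate $H$ lazily. When a copy of $u$ is first queried, draw a Poisson number of random edges at $u$, with mean $d_0K\deg(u)/(2mk_u)$. Attach each to a random copy of its other endpoint. Discard those that lead to previously queried vertices, and use the edges already generated from those vertices instead. All the draws for a batch can be made in parallel.

To obtain a uniform vertex, choose a random endpoint $v$ of a random edge with probability $K/N$, and a uniform vertex $v$ of $\Psi$ otherwise. With probability $k_v/(1+K\deg(v)/2m)$, return a random copy of $v$. Each copy is then returned with probability exactly $1/N$. In the remaining case, report an isolated vertex. Its name is not needed: our algorithm requests uniform vertices only in $\Draw$, and a trial that starts at an isolated vertex scores $0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sums}]
Let $p_0$ be the point mass at $v$. Write $Ap_{i-1}=p_i+p_i'$, where $p_i$ holds the entries that are at least $N^{-1/2}$ and $p_i'$ holds the rest. These vectors can be computed with $t\sqrt N$ queries in $t$ rounds.

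The number $p_t(z)$ is the total probability of the walks from $v$ to $z$ that stay in the supports of the vectors $p_i$. The number $p_i'(u)$ is the total probability of the length-$i$ walks that first leave these supports at time $i$, at the vertex $u$. A walk of either kind can be sampled, in proportion to its probability, by tracing back through the vectors.

Run a walk $z=u_t,u_{t-1},\dots,u_1$ of $A$. Form a measure on walks from $v$ to $z$ as follows. It contains all walks of the first kind, with their probabilities. For each $i$, it also contains the walks counted by $p_i'(u_i)$, with their probabilities, each extended by $u_{i+1},\dots,u_t$. Since $A$ is symmetric, the expectation of this measure gives every walk from $v$ to $z$ its true probability. Its random part has total mass at most $tN^{-1/2}$.

Average $\lceil\sqrt N\xi^{-2}\ln^3N\rceil$ independent copies of the measure. By the Chernoff bound, w.o.p.\ both its total mass and its integral of $\E[\cF(\cdot)]$ are within $\frac\xi4(A^t(v,z)+1/N)$ of their expectations. Draw $\lceil\xi^{-2}\ln^2N\rceil$ walks from the normalized average, and call $\cF$ on each. Return the mean of the results times the total mass, or $0$ if the mass is zero. Hoeffding's inequality gives the stated error.
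\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quantile}]
For (i), suppose $G(a)=F_v(a)+\Delta$ with $\Delta>0$. For $p\in(F_v(a),G(a))$, the position $b=a_v(p,1)$ satisfies $b\ge a$ and $F_v(b)<p$. So $(G-F_v)(b)\ge G(a)-p$. Integrating over $p$ gives $\Delta^2/2$, and $\varsigma=1$ has probability $\frac12$. If instead $G(a)=F_v(a)-\Delta$, take $p\in(G(a),F_v(a))$ and $b=a_v(p,0)$. Then $b\le a$ and $F_v(b)\ge p$, and the same calculation applies.

For (ii), draw $b$ from the distribution of $G$. The left side is the probability that exactly one of $a_u(\chi)$ and $a_v(\chi)$ is at least $b$. For fixed $b$ and $\varsigma$, this requires $p$ to lie between $F_u(b-1+\varsigma)$ and $F_v(b-1+\varsigma)$.

For (iii), the left side equals $\E_{a\sim\mu_u}[1-F_v(a)-F_v(a-1)]=1-2\,\E_\chi[F_v(a_u(\chi))]$. This expression vanishes when $v=u$. Subtracting that case gives the claim.
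\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lb}]
We use the lower bound of \cite{FMW26} for the communication game DIHP, specialized to a single equality constraint over $\mathbb Z_q$. It gives the following. For all constants $q$ and $C$, there is a distribution on streams of $\Theta(n)$ pairs $(u,v)$ of vertices, with at least $Cn$ pairs, such that $p$-pass algorithms need $\Omega(\sqrt n/p)$ space to distinguish two ways of labeling the pairs:
\begin{itemize}[nosep]
\item each pair has label $x_v-x_u$, for a uniformly random $x\in\mathbb Z_q^n$;
\item the labels are independent and uniform in $\mathbb Z_q$.
\end{itemize}
Turn a pair with label $1$ into the edge $u\to v$, and a pair with label $-1$ into the edge $v\to u$. Drop all other pairs.

In the first case, order the vertices by a random cyclic shift of $x$. This shows that the value is at least $1-1/q$ whenever there is an edge. In the second case, with high probability $m\ge Cn/q$ edges remain, and their directions are independent and uniform. An acyclic orientation is determined by its out-degrees, so the underlying graph has at most $(1+2m/n)^n$ of them. By Hoeffding's inequality and a union bound, the value is at most $\frac12+\frac\epsilon4$ with high probability, once $C$ is large.

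For large $q$, a $(\frac12+\epsilon)$-approximation, repeated a constant number of times, therefore distinguishes the two cases.
\end{proof}

\end{document}
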